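\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{example1*}{Example: Genus five}
\newtheorem*{example2*}{Example: Markings}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\hE{\widehat{\mathcal E}}
\def\LL{{\mathcal L}}
\def\OO{{\mathcal O}}
\def\T{{\mathcal T}}
\def\cS{{\mathcal S}}
\def\h{{\mathbf h}}
\def\reg{{\mathsf R}}
\def\Pic{\operatorname{Pic}}
\def\Num{\operatorname{Num}}
\def\Spec{\operatorname{Spec}}
\def\Aut{\operatorname{Aut}}
\def\Sym{\operatorname{Sym}}
\def\GL{\operatorname{GL}}
\def\Nm{\operatorname{Nm}}

\begin{document}

\title{Moduli of polarized Enriques surfaces over the integers}
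\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 2$ we determine the irreducible components of the moduli stack $\E_g$ of polarized Enriques surfaces of genus $g$, with their multiplicities and intersections, over every algebraically closed field and over $\ZZ$. Knutsen's description over $\CC$ holds unchanged in odd characteristic. In characteristic $2$, a numerical type of polarization gives two reduced components if it is not $2$-divisible, and otherwise three components, one of which is double. Every irreducible component of $\E_g$ over $\ZZ$ is regular and flat. The main step is to prove, without periods, that the monodromy on the Picard group is as large as possible for each type of Enriques surface in each characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Fix $g\geq 2$. We write $\E_g$ for the moduli stack over $\ZZ$ of pairs $(S,L)$, where $S$ is an Enriques surface and $L\in\Pic S$ is ample with $L^2=2g-2$, and $\hE_g$ for the stack in which only the numerical class of $L$ is retained. The forgetful map $\rho:\E_g\to\hE_g$ is a torsor under the group scheme $\Pic^\tau$, which has order two. An Enriques surface over an algebraically closed field is {\it classical} if $\Pic^\tau$ is \'etale. In characteristic $2$ there are two more {\it types}: the surface is {\it ordinary} if $\Pic^\tau\simeq\mu_2$, and {\it supersingular} if $\Pic^\tau\simeq\alpha_2$.

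Let $N=U\oplus E_8(-1)$ be the Enriques lattice, $N^+$ the set of its vectors in one of the two halves of the cone $\{x^2>0\}$, and $W$ the group of isometries preserving $N^+$. The isometry class of the polarization is locally constant in families. Hence there are decompositions into open and closed substacks
\[
\E_g=\coprod_h\E_h,\qquad \hE_g=\coprod_h\hE_h,
\]
where $h$ runs through the $W$-orbits of vectors of square $2g-2$ in $N^+$. A subscript $k$ will denote base change to a field $k$.

Over $\CC$, the period map shows that each $\hE_{h,\CC}$ is irreducible, and Gritsenko and Hulek \cite{GH} asked when $\E_{h,\CC}$ is. After partial results in \cite{CDGK}, Knutsen \cite[Thm.~1.1]{Kn} proved that this happens if and only if $h\notin 2N$, and he deduced a list of all components of $\E_{g,\CC}$ \cite[Thm.~1.4]{Kn}. His proof starts from the irreducibility of $\hE_{h,\CC}$, and so depends on periods. In positive characteristic, the closest result we know of is due to Liedtke \cite{Li}, who treated one orbit: the {\it Cossec--Verra polarization}, of genus $3$. Its moduli stack is irreducible in odd characteristic and has two components in characteristic $2$; see also \cite{EHS} and \cite[Ch.~5]{CDL}. We settle two questions for all $h$:
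\begin{itemize}
\item[(1)] What are the irreducible components of $\hE_{h,k}$ and $\E_{h,k}$ in arbitrary characteristic?
\item[(2)] How do they fit together over $\ZZ$?
\end{itemize}

The answer to (1) is as follows.

\begin{thm}\label{main1}
Let $k$ be an algebraically closed field of characteristic $p\geq 0$, and let $h\in N^+$. Both $\hE_{h,k}$ and $\E_{h,k}$ have pure dimension $10$.
\begin{itemize}
\item[(a)] Let $p\neq 2$. Then $\hE_{h,k}$ is smooth and irreducible. The stack $\E_{h,k}$ is smooth and irreducible if $h\notin 2N$, and is a disjoint union of two copies of $\hE_{h,k}$ if $h\in 2N$.
\item[(b)] Let $p=2$. Then $\hE_{h,k}$ is reduced and has exactly two irreducible components, the closures of the classical locus and of the ordinary locus. If $h\notin 2N$, the same holds for $\E_{h,k}$. If $h\in 2N$, then $\E_{h,k}$ has exactly three irreducible components: two of multiplicity one whose general members are classical, and one of multiplicity two whose general member is ordinary.
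\item[(c)] In each of the stacks in {\rm (b)}, the supersingular locus is irreducible of dimension $9$, and it is the set-theoretic intersection of any two distinct components.
\end{itemize}
\end{thm}

In particular, $\E_{h,k}$ is connected for {\it every} $h$ in characteristic $2$. There, $2$-divisibility shows up as a failure of reducedness. For (2) we prove:

\begin{thm}\label{main2}
For every $h\in N^+$, the stack $\hE_h$ is irreducible, regular and flat over $\ZZ$.
\begin{itemize}
\item[(a)] If $h\notin 2N$, then $\E_h$ is also irreducible, regular and flat over $\ZZ$. It is smooth over $\ZZ$ along the ordinary locus. It is semistable at the geometric generic point of the supersingular locus: its versal ring there is $\Lambda[[t_1,\ldots,t_m]]/(t_1t_2-2)$, where $\Lambda$ is the ring of Witt vectors.
\item[(b)] If $h\in 2N$, then $\E_h$ is the union of two copies of $\hE_h$, which meet exactly along the non-classical locus.
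\end{itemize}
\end{thm}

The regularity of $\hE_h$ is a statement about deformations of unpolarized surfaces, and is due to Ekedahl, Hyland and Shepherd-Barron \cite{EHS} and Schr\"oer \cite{Sch1}.

To list the components, let $\Phi_g$ be the set of Knutsen's {\it $\phi$-vectors} of genus $g$. These are the tuples of integers $0<\phi_1\leq\cdots\leq\phi_{10}$ such that
\[
3\,\Big|\sum\phi_i,\qquad \phi_1+\cdots+\phi_7\geq 2(\phi_8+\phi_9+\phi_{10}),\qquad \frac19\Big(\sum\phi_i\Big)^2-\sum\phi_i^2=2g-2 .
\]
Let $\Phi_g^{\rm ev}\subset\Phi_g$ consist of the tuples with all entries even.

\begin{corollary}\label{cor:list}
The irreducible components of $\E_g$, and those of $\E_{g,k}$ for $p\neq 2$, are indexed by $\Phi_g\sqcup\Phi_g^{\rm ev}$. For $p=2$, the irreducible components of $\E_{g,k}$ are indexed by $\Phi_g\sqcup\Phi_g\sqcup\Phi_g^{\rm ev}$ and the connected components by $\Phi_g$. The stack $\E_{g,k}$ is nonreduced if and only if $p=2$ and $g\equiv 1\pmod 4$.
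\end{corollary}

Theorem \ref{thm:tuples} below gives the components, more generally, for surfaces with any finite number of line bundles. These results come from a computation of monodromy.

\begin{thm}\label{main3}
Fix an algebraically closed field $k$ and a type occurring over $k$. There is an Enriques surface $S$ of this type, over an algebraically closed extension $\Omega$ of $k$, with the following properties.
\begin{itemize}
\item[(a)] Every Enriques surface of this type over an algebraically closed extension of $k$ is a specialization of $S$.
\item[(b)] $S$ contains no $(-2)$-curve.
\item[(c)] Every automorphism of the group $\Pic S$ preserving the intersection form and the positive cone is induced by an automorphism of $S$ as a $k$-scheme.
\end{itemize}
\end{thm}

The automorphisms in (c) are allowed to act on $\Omega$. Part (a) is essentially Liedtke's theorem, and (b) is contained in \cite[Thm.~B]{Ma} when the canonical cover is smooth. The new part is (c). Over $\CC$, its analogue for $\Num S$ follows from the Torelli theorem (cf.\ \cite{BP}), and Dolgachev and Markushevich \cite{DM} computed the monodromy on the half-fibers of an isotropic $10$-sequence. We use neither these results nor those of \cite{Kn}, so we also obtain a new proof over $\CC$.

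The idea is that Liedtke's theorem makes the monodromy transitive on Cossec--Verra classes. It then suffices to realize the stabilizer of one such class, which is the finite group $W(D_9)$. We do this by producing double transitivity and a reflection, following the pattern of Harris \cite{Ha}.

Section \ref{sec:lattice} contains what we need about the lattice $N$ and about Picard groups in families. In \S\ref{sec:quadrics} we recall the construction of Enriques surfaces from three quadrics, define the surface $S$, and find a degeneration with a single node. Theorem \ref{main3} is proved in \S\ref{sec:monodromy}, and the other results in \S\ref{sec:proofs}.

\section{The Enriques lattice and Picard groups in families}\label{sec:lattice}

We use the following standard description of $N$, cf.\ \cite[Ch.~II, \S5]{CD}. There are vectors $f_1,\ldots,f_{10}$ with $f_i\cdot f_j=1-\delta_{ij}$ which, together with $d=\frac13\sum f_i\in N^+$, generate $N$. The vectors
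\[
r_0=d-f_8-f_9-f_{10},\qquad r_i=f_{i+1}-f_i\quad(1\leq i\leq 9)
\]
are {\it roots}, that is, have square $-2$, and form a basis of $N$. The group $W$ is generated by the reflections $s_{r_i}$, where $s_r(x)=x+(x\cdot r)r$, and it is transitive on roots. Each $W$-orbit in $N^+$ contains exactly one $h$ with $h\cdot r_i\geq 0$ for all $i$. The stabilizer of this $h$ is finite and is generated by the $s_{r_i}$ that fix it.

The first lemma is the lattice-theoretic part of \cite[Thm.~1.4]{Kn}.

\begin{lemma}\label{lemma:phi}
The $W$-orbits of vectors of square $2g-2$ in $N^+$ are in bijection with $\Phi_g$. The orbits contained in $2N$ correspond to $\Phi_g^{\rm ev}$.
\end{lemma}

\begin{proof}
By unimodularity, $h\mapsto(\phi_i)=(h\cdot f_i)$ identifies $N$ with the group of integer tuples whose sum is divisible by $3$. Under this identification $2N$ consists of the tuples with even entries. Inverting the Gram matrix of the $f_i$ gives $h^2=\frac19(\sum\phi_i)^2-\sum\phi_i^2$. A vector of positive square lies in $N^+$ if and only if $\phi_1>0$. The remaining inequalities defining $\Phi_g$ are the conditions $h\cdot r_i\geq 0$.
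\end{proof}

\begin{lemma}\label{lemma:simple}
The $W$-module $N/2N$ is simple.
\end{lemma}

\begin{proof}
If a submodule contains $v\neq 0$, choose $i$ with $v\cdot r_i$ odd. The submodule contains $s_{r_i}(v)-v=r_i$, hence all roots.
\end{proof}

Let $c\in N^+$ be the vector with $\phi$-vector $(2,\ldots,2,3)$. Its orbit consists of all $h\in N^+$ with $h^2=4$ and $|h\cdot f|\geq 2$ for every nonzero isotropic $f$, cf.\ \cite[\S3.2]{DH}. A {\it Cossec--Verra polarization} is a nef line bundle whose class lies in this orbit.

On any Enriques surface, the nef cone is a fundamental chamber for the action on the positive cone of the group generated by reflections in $(-2)$-curves \cite[\S2.2]{CDL}. Hence Cossec--Verra polarizations always exist, and ample classes have trivial stabilizer in this reflection group.

For $1\leq i\leq 9$ put $e_i=f_i-\frac12c$. Then $e_i\cdot c=0$ and $e_i\cdot e_j=-\delta_{ij}$. The $r_i$ orthogonal to $c$ are $r_0=-e_8-e_9$ and $r_i=e_{i+1}-e_i$ for $1\leq i\leq 8$. So the stabilizer $W_c$ is $W(D_9)$, the group of signed permutations of $e_1,\ldots,e_9$ with an even number of sign changes, and the roots orthogonal to $c$ are the $\pm e_i\pm e_j$. The group $W_c$ permutes the nine pairs of primitive isotropic vectors
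\begin{equation}\label{eq:pairs}
\{f_i,\;c-f_i\}=\{\tfrac12c\pm e_i\},\qquad 1\leq i\leq 9 .
\end{equation}

\begin{lemma}\label{lemma:D9}
Let $M\subset W_c$ be a subgroup such that
\begin{itemize}
\item[(i)] $M$ is doubly transitive on the nine pairs \eqref{eq:pairs};
\item[(ii)] $M$ contains the reflection in a root;
\item[(iii)] every $M$-invariant vector of $N\otimes\QQ$ is a multiple of $c$.
\end{itemize}
Then $M=W_c$.
\end{lemma}

\begin{proof}
The set $\Delta$ of roots $r$ with $s_r\in M$ is nonempty and $M$-stable. By (i), either $\Delta$ contains both $e_i+e_j$ and $e_i-e_j$ for all $i\neq j$, or it contains exactly one of them for all $i\neq j$. In the first case $M=W_c$.

In the second case choose $e_i'=\pm e_i$ with $e_1'-e_j'\in\Delta$ for all $j>1$. Then $\Delta=\{e_i'-e_j'\}$, so each element of $M$ sends $\sum e_i'$ to $\pm\sum e_i'$. The minus sign would require nine sign changes, while the parity of the number of sign changes is the same in the bases $(e_i)$ and $(e_i')$. So $M$ fixes $\sum e_i'$, contradicting (iii).
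\end{proof}

We turn to families. For elements $a,b$ of a ring $A$ with $ab=2$, let
\[
G_{a,b}=\Spec A[s]/(s^2-as),\qquad\text{with group law }(s,s')\mapsto s+s'-bss'.
\]
By \cite{TO}, every finite locally free group scheme of order two is locally of this form, the pair $(a,b)$ is unique up to $(a,b)\mapsto(\lambda a,\lambda^{-1}b)$ with $\lambda$ a unit, and the Cartier dual of $G_{a,b}$ is $G_{b,a}$. These group schemes are killed by $2$. A {\it family of Enriques surfaces} is a smooth proper morphism of algebraic spaces whose geometric fibers are Enriques surfaces. We will use the following known facts.

\begin{proposition}\label{prop:known}
\begin{itemize}
\item[(a)] For a family of Enriques surfaces, $\Pic^\tau$ is finite locally free of order two, and $\Num=\Pic/\Pic^\tau$ is an \'etale locally constant sheaf of lattices with fiber $N$.
\item[(b)] An Enriques surface $S$ has $h^0(\T_S)=h^2(\T_S)\leq 1$ and $\chi(\T_S)=-10$. One has $h^2(\T_S)=0$ if $p\neq 2$, if $S$ is ordinary, or if $S$ is classical and has no $(-2)$-curve.
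\item[(c)] In characteristic $p>0$, the hull over the Witt vectors of the deformation functor of a classical Enriques surface is regular.
\end{itemize}
\end{proposition}

For (a) see \cite[\S4]{EHS} and \cite[\S5]{Sch2}. For (b) see \cite[\S1]{Li} and \cite[\S1.4]{CDL}: the classical surfaces with $h^2(\T_S)=1$ are the exceptional ones of \cite{ES}, and these contain $(-2)$-curves. Part (c) is proved in \cite{Sch1} for exceptional surfaces, and the other classical surfaces are unobstructed.

Write locally $\Pic^\tau=G_{a,b}$. The classical locus is $\{a\neq 0\}$, and in characteristic $2$ the ordinary locus is $\{b\neq 0\}$. In particular both are open in a family over a field. Multiplication by $2$ on $\Pic$ factors through a homomorphism
\begin{equation}\label{eq:double}
\Num\longrightarrow\Pic,
\end{equation}
so twice a numerical class has a canonical lift.

Let $\h=(h_1,\ldots,h_n)\in N^n$ with $h_1\in N^+$. We denote by $\hE_\h$ the stack of families of Enriques surfaces with $n$ sections of $\Num$, the first one ample, which on each geometric fiber correspond to $\h$ under some isometry with $N$. Using sections of the relative Picard scheme instead gives a $(\Pic^\tau)^n$-torsor $\rho:\E_\h\to\hE_\h$. For $n=1$ these are the stacks of the introduction, which are algebraic, quasi-separated and of finite type over $\ZZ$ by the usual Hilbert scheme construction. The same then holds for all $n$: since $h_1$ has finite stabilizer, $\hE_\h\to\hE_{h_1}$ is finite \'etale and $\E_\h\to\E_{h_1}$ is finite.

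\section{Quotients of intersections of three quadrics}\label{sec:quadrics}

Let $a,b$ be as above, and let $G=G_{b,a}$ act on the coordinates $x_i,y_i$ $(i=1,2,3)$ of $\PP^5$ by
\[
x_i\mapsto x_i,\qquad y_i\mapsto y_i+sz_i,\qquad\text{where } z_i=x_i-ay_i .
\]
Each $\langle x_i,y_i\rangle$ is a copy of the regular representation $\reg$. The action is free outside the fixed locus
\[
F=\{x_1=x_2=x_3=0\}\cup\{z_1=z_2=z_3=0\}.
\]
Using $s^2=bs$ and $ab=2$, one checks that the twelve quadrics
\begin{equation}\label{eq:quadrics}
x_ix_j\ \ (i\leq j),\qquad y_i^2-bx_iy_i,\qquad x_iy_j+x_jy_i-ay_iy_j\ \ (i<j)
\end{equation}
are invariant.

Until the end of \S\ref{sec:monodromy} we fix an algebraically closed field $k$ and a type. We take $(a,b)=(1,2)$, $(0,1)$ or $(0,0)$ according as the type is classical, ordinary or supersingular. Thus $G$ is $\mu_2$, $\ZZ/2\ZZ$ or $\alpha_2$, respectively. In each case \eqref{eq:quadrics} is a basis of the space $V$ of invariant quadrics, and $V$ has no base point on $\PP^5$. Put
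\[
Y=(\PP^5\setminus F)/G .
\]
The linearized bundle $\OO(1)$ descends to a line bundle $\LL$ on $Y$, and $V\subset H^0(Y,\LL^{2})$.

\begin{lemma}\label{lemma:Y}
The fivefold $Y$ is smooth, and $V$ separates its points and tangent vectors.
\end{lemma}

\begin{proof}
Let $\GL_3$ act by the same matrix on the $x_i$ and on the $y_i$. This commutes with $G$, and moves any two points of $\PP^5\setminus F$ into the $G$-stable open set $x_1z_1\neq 0$. There we set $x_1=1$. Among the quadrics \eqref{eq:quadrics} we find the functions
\begin{equation}\label{eq:chart}
x_2,\quad x_3,\quad v_2=y_2z_1+x_2y_1,\quad v_3=y_3z_1+x_3y_1,\quad w=y_1^2-by_1 .
\end{equation}
The coordinate ring of the open set is $k[x_2,x_3,v_2,v_3,y_1,z_1^{-1}]$, and $z_1^2=1+a^2w$. So it is free of rank two over the normal ring $k[x_2,x_3,v_2,v_3,w,(1+a^2w)^{-1}]$, which is therefore the ring of invariants. Thus \eqref{eq:chart} identifies the corresponding open subset of $Y$ with an open subset of $\mathbb A^5$.
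\end{proof}

Let $k'\supset k$ be algebraically closed. For $u=(Q_1,Q_2,Q_3)\in V^3(k')$, let $X_u\subset\PP^5_{k'}$ and $S_u\subset Y_{k'}$ be the zero schemes of $u$. If $X_u\cap F=\emptyset$, then $X_u$ is a complete intersection surface, because $F$ contains a plane, and $X_u\to S_u$ is a $G$-torsor. We call $u$ {\it admissible} if, in addition, $S_u$ has at most rational double points.

The first half of the next theorem is the construction of Bombieri, Mumford and Reid \cite[\S3]{BM}. The converse is due to Cossec \cite{Co} and Verra \cite{Ve} away from characteristic $2$, and to Liedtke in general.

\begin{thm}[{\cite[\S3]{Li}}]\label{thm:liedtke}
If $u$ is admissible, then the minimal resolution of $S_u$ is an Enriques surface of the chosen type, and $\LL$ pulls back to a Cossec--Verra polarization on it. Every Enriques surface of this type over $k'$, with any Cossec--Verra polarization, arises in this way.
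\end{thm}

Let $\eta$ be the generic point of the affine space $V^3$, and $\kappa=k(\eta)$. Then $X_\eta$ misses $F$, and $S_\eta$ is smooth by Lemma \ref{lemma:Y} and Bertini's theorem. Choose an algebraically closed field $\Omega$ of infinite transcendence degree over $\kappa$, and define
\[
S=S_\eta\otimes_\kappa\Omega,\qquad L=\LL|_S .
\]
We call $S$ the {\it generic surface} of the chosen type. All its line bundles are defined over the algebraic closure $\bar\kappa$. We identify $\Num S$ with $N$ so that $[L]=c$.

By a {\it generic arc} we mean a point $u(t)\in V^3(k'[[t]])$ whose $36$ coordinates are algebraically independent over $k$. Since $k'((t))$ has infinite transcendence degree over $k'(t)$, there is a generic arc with any prescribed reduction modulo $t^2$.

\begin{lemma}\label{lemma:arc}
Let $u(t)$ be a generic arc with $u(0)$ admissible, and put $\cS=S_{u(t)}$. There exist a finite normal extension of $k'((t))$, with valuation ring $A'$, and a morphism $\cS'\to\cS\otimes A'$ which is the minimal resolution on each fiber, such that $\cS'$ is a projective family of Enriques surfaces over $A'$ and every line bundle on its closed fiber extends to $\cS'$.
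\end{lemma}

\begin{proof}
The scheme $\cS$ is flat and projective over $k'[[t]]$, and its generic fiber is a base change of $S_\eta$. By Artin's theorem \cite{Ar}, a flat family of surfaces with rational double points over a complete discrete valuation ring has, after a finite base change, a simultaneous minimal resolution $\cS'$ as an algebraic space. This is a family of Enriques surfaces by Theorem \ref{thm:liedtke}.

By Proposition \ref{prop:known}(a), its Picard scheme is a disjoint union of finite flat schemes over the base. Hence a finite set of generators of the Picard group of the closed fiber extends after a further finite base change, which we may take to be normal. Extending an ample bundle shows that $\cS'$ is projective.
\end{proof}

\begin{corollary}\label{cor:special}
Every point $[S',L_1',\ldots,L_n']$ of $\E_{\h,k}$ of the chosen type is a specialization of a point $[S,L_1,\ldots,L_n]$ with $L_i\in\Pic S$. If, for a given $j$, the bundle $L_j'$ is a Cossec--Verra polarization, then one can take $L_j=L$.
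\end{corollary}

\begin{proof}
Choose a Cossec--Verra polarization on $S'$, equal to $L_j'$ in the second case. Represent it by an admissible $u$, and apply Lemma \ref{lemma:arc} to a generic arc through $u$. Extend the $L_i'$ to $\cS'$ and restrict them to the geometric generic fiber.
\end{proof}

Varying $a$ and $b$ moves a supersingular surface out of its type, as in \cite[\S4]{Li}.

\begin{lemma}\label{lemma:type}
Suppose that $S$ is supersingular. For any $a,b\in t\,\Omega[[t]]$ with $ab=0$, there is a family of Enriques surfaces over $\Omega[[t]]$ with closed fiber $S$ and $\Pic^\tau\simeq G_{a,b}$.
\end{lemma}

\begin{proof}
Keep the coefficients of the three quadrics with respect to \eqref{eq:quadrics}, and substitute the new values of $a$ and $b$. The resulting complete intersection is flat over $\Omega[[t]]$ and misses $F$. Its quotient by the free action of $G_{b,a}$ is flat and projective with closed fiber $S$, so it is a family of Enriques surfaces. The $G_{b,a}$-torsor defines a homomorphism $G_{a,b}\to\Pic^\tau$. This is an isomorphism on the closed fiber, where the torsor is nontrivial, and hence is an isomorphism.
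\end{proof}

We will also need a surface with exactly one node. We construct it directly, as projective duality is not available in characteristic $2$.

\begin{proposition}\label{prop:node}
There is a generic arc $u(t)\in V^3(k[[t]])$ such that $u(0)$ is admissible, $S_{u(0)}$ has exactly one singular point, which is of type $A_1$, and the total space $S_{u(t)}$ is regular.
\end{proposition}

\begin{proof}
Consider the invariant quadric
\[
q=(x_2y_3+x_3y_2-ay_2y_3)+(y_2^2-bx_2y_2).
\]
It is nondegenerate in the four variables $x_2,x_3,y_2,y_3$, and does not vanish identically on any component of $F$. Regularity descends along the flat cover $\PP^5\setminus F\to Y$. So the fourfold $Y_q=\{q=0\}\subset Y$ is smooth away from the image $\ell$ of the vertex of $q$. In the chart \eqref{eq:chart}, $\ell$ is the $w$-axis. Substituting $y_j=(v_j-x_jy_1)/z_1$ shows that $q$ is a quadratic form in $x_2,x_3,v_2,v_3$, with coefficients depending on $w$, which is nondegenerate at $w=0$.

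Let $P$ be the origin of the chart, and $V_P\subset V$ the hyperplane of quadrics vanishing at $P$. Put $u_0=(Q_1,Q_2,q)$ with $Q_1,Q_2\in V_P$ general. The quadrics $y_i^2-bx_iy_i\in V_P$ have no common zero on $F$, so $X_{u_0}\cap F=\emptyset$.

By Lemma \ref{lemma:Y}, the base scheme of $V_P$ on $Y$ is the reduced point $P$. Hence $S_{u_0}$ meets $\ell$ only at $P$, and $\{Q_1=Q_2=0\}$ is smooth at $P$ with a general three-dimensional tangent space. On that space the quadratic part of $q$ defines a smooth conic. So $P$ is a singular point of type $A_1$.

Now let $y\in Y_q\setminus\ell$, and let $\nu(y)$ be the rank of the evaluation map
\[
V_P\longrightarrow\OO_{Y_q,y}/\mathfrak m_y^2\simeq k^5 .
\]
The evaluation map on $V$ is onto, so $\nu(y)\geq 4$. If $x_2$ and $x_3$ do not both vanish at $y$, there is a linear form in $x_1,x_2,x_3$ vanishing at $y$ and not at $P$. Its square lies in $V\setminus V_P$ and in $\mathfrak m_y^2$, whence $\nu(y)=5$. Thus $\nu(y)=4$ only on a set of dimension at most $3$.

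The pairs $(Q_1,Q_2)$ which vanish at $y$ and have dependent differentials on $Y_q$ there form a set of codimension $2+(\nu(y)-2)=\nu(y)$ in $V_P^2$. As $\dim Y_q=4$, a general pair does this at no $y$. So $S_{u_0}\setminus\{P\}$ is smooth.

Finally, take a generic arc with $u(t)\equiv(Q_1,Q_2,q+tx_1^2)$ modulo $t^2$. At $P$ its three equations have the independent differentials $dQ_1,dQ_2,dt$, so the total space is regular.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{sec:monodromy}

Let $\Gamma$ be the group of automorphisms of $\Pic S$ induced by automorphisms of the $k$-scheme $S$. It preserves the intersection form and the ample cone. Two tuples of line bundles on $S$ define the same point of $\E_{\h,k}$ if and only if they lie in the same $\Gamma$-orbit. Indeed, both tuples are defined over finitely generated extensions of $k$. If they give the same point, they become isomorphic over a common finitely generated extension of these two fields. That extension can be embedded in $\Omega$, and any $k$-isomorphism between finitely generated subfields of $\Omega$ extends to an automorphism of $\Omega$. The converse is clear.

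\begin{lemma}\label{lemma:transitive}
The surface $S$ has no $(-2)$-curve, and $\Gamma$ is transitive on the line bundles whose class lies in $Wc$.
\end{lemma}

\begin{proof}
Let $L'$ be a Cossec--Verra polarization on $S$, and put $\h=(c,[L'])$. By Corollary \ref{cor:special}, the point $[S,L,L']$ of $\E_{\h,k}$ is a specialization of a point $[S,L'',L]$. So in $\E_{c,k}$ the point $[S,L]$ is a specialization of $[S,L'']$. By the same corollary $[S,L'']$ is a specialization of $[S,L]$, and therefore these two points coincide. The finite morphism $\E_{\h,k}\to\E_{c,k}$ has no nontrivial specializations within a fiber, so $[S,L,L']=[S,L'',L]$. Hence $L'\in\Gamma L$. In particular, $L'$ is ample.

Suppose that $C\subset S$ is a $(-2)$-curve. As $W$ is transitive on roots, some $c'\in Wc$ is orthogonal to $C$. Choose a product $\gamma$ of reflections in $(-2)$-curves such that $\gamma c'$ is nef. Then $\gamma c'$ is ample by the above, yet it is fixed by $\gamma s_C\gamma^{-1}$, a contradiction.

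Thus every class in $N^+$ is ample on $S$, and the first paragraph applies to every line bundle with class in $Wc$.
\end{proof}

Let $\Gamma_0\subset\Gamma$ be the image of $\Aut(\Omega/\kappa)$, or equivalently of $\Aut(\bar\kappa/\kappa)$. It fixes $L$, so its image $M$ in $W$ lies in $W_c$. The next three lemmas verify the hypotheses of Lemma \ref{lemma:D9}. The first uses the classical relation between pairs of genus one pencils and quadrics of rank four.

\begin{lemma}\label{lemma:2trans}
The group $M$ is doubly transitive on the nine pairs \eqref{eq:pairs}.
\end{lemma}

\begin{proof}
The map $\pi:X=X_\eta\otimes\Omega\to S$ is the canonical double cover. So $X$ is integral, $\pi^*\omega_S$ is trivial, and $\pi_*\OO_X$ is an extension of $\omega_S$ by $\OO_S$, cf.\ \cite[\S\S1--2]{Li}.

Let $E$ be a line bundle whose class belongs to one of the pairs. This class is primitive, isotropic and, by Lemma \ref{lemma:transitive}, nef. So $E$ is a half-fiber: $h^0(E)=h^0(E+K_S)=1$, $h^1(E)=0$, and $|2E|$ is a base point free pencil \cite[\S2.2]{CDL}. Therefore $B=H^0(X,\pi^*E)$ has dimension two and $B^G=H^0(S,E)$ has dimension one. For each of our three groups this forces $B\simeq\reg$.

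The pencil $B$ has no base point. To see this, take a basis $\beta,\beta'$ with $\beta$ invariant. The trace of $\beta'$ is a multiple of $\beta$. If $\Nm(\beta')$ were a multiple of $\beta^2$, then $\beta'/\beta$ would be algebraic over $\Omega$, hence constant. So $\beta^2$ and $\Nm(\beta')$ span $H^0(2E)$, and $\beta,\beta'$ have no common zero.

Now choose $E_i$ of class $f_i$. The pencils attached to $E_i$ and $L-E_i$ define a morphism $\psi_i:X\to\PP^1\times\PP^1$ with $\psi_i^*\OO(1,1)\simeq\OO_X(1)$. It is finite, hence surjective. So the sections of $\OO(1,1)$ pull back to a submodule
\[
B_i\simeq\reg\otimes\reg\simeq\reg^{\oplus 2}\qquad\text{of}\qquad H^0(\OO_X(1))=\reg^{\oplus 3}.
\]
The Segre relation is a nondegenerate quadric $q_i\in\Sym^2B_i$ vanishing on $X$. It gives a point of the plane $\Pi\subset\PP(V)_\Omega$ spanned by the equations of $X$; here $\PP(V)$ is the space of lines in $V$. The quadric $q_i$ depends only on the $i$-th pair \eqref{eq:pairs}, and its two rulings recover that pair. We thus get nine distinct points $q_i\in\Pi$, which $\Aut(\Omega/\kappa)$ permutes in the same way as the pairs.

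Let $B_0=\langle x_2,y_2,x_3,y_3\rangle$ and $V_0=V\cap\Sym^2B_0$, so that $\dim V_0=6$. The group $H$ of $G$-automorphisms of $\reg^{\oplus 3}$ is open in a vector space of dimension $18$, and the stabilizer of $B_0$ has dimension $14$. Hence the closure $Z$ of $H\cdot\PP(V_0)$ in $\PP(V)=\PP^{11}$ is irreducible of dimension at most $9$. Since $\reg$ is an injective $G$-module, $B_i$ is a direct summand of $\reg^{\oplus 3}$, with complement isomorphic to $\reg$ by Krull--Schmidt. So $B_i$ is an $H(\Omega)$-translate of $B_0$, and $q_i\in Z\cap\Pi$. This intersection is finite, as $\Pi$ is the generic plane.

Consider the variety $J$ of triples $(z,z',u)$, where $z\neq z'$ are points of $Z$ and $u\in V^3$ spans a plane containing them. It is a bundle with irreducible fibers over the complement of the diagonal in $Z\times Z$, so it is irreducible. Its fiber over $\eta\in V^3$ is nonempty, finite and irreducible, hence a single point. Thus $\Aut(\Omega/\kappa)$ is transitive on ordered pairs of distinct points of $Z\cap\Pi$, and in particular on the pairs $(q_i,q_j)$.
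\end{proof}

The second lemma is a form of the Picard--Lefschetz formula. We prove it by comparing conjugate simultaneous resolutions, in the spirit of \cite{LM}; this works in all characteristics.

\begin{lemma}\label{lemma:reflection}
The group $M$ contains the reflection in a root.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma:arc} to the arc of Proposition \ref{prop:node}. Let $S_0$ be the closed fiber of $\cS'$, and $C\subset S_0$ the $(-2)$-curve over the node $P$. Embed $\bar\kappa$ in an algebraic closure of $k((t))$, compatibly with the arc. Specialization then identifies $\Num S$ with $\Num S_0$, and the finite group $\Sigma=\Aut(A'/k[[t]])$ acts on this lattice through a subgroup of $M$.

An element $\sigma\in\Sigma$ acts on $(\cS\otimes A')\setminus\{P\}=\cS'\setminus C$, and is the identity on the closed fiber $S_0\setminus C$. Let $\D$ be a line bundle on $\cS'$, with class $D$. Then $\sigma^*(\D|_{\cS'\setminus C})$ extends to the regular scheme $\cS'$, and the extension agrees with $\D$ on $S_0\setminus C$. Hence
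\[
\sigma(D)=D+m(D)\,C
\]
for a linear form $m$ on $\Num S_0$. Since $\sigma$ is an isometry, $m(D)\,(D\cdot C-m(D))=0$ for all $D$. So $\sigma$ acts either trivially or as $s_C$.

Suppose that every $\sigma$ acts trivially, and take $\D$ ample. Its norm to the generic fiber of $\cS$ has as its class a positive multiple of $\sum_\sigma\sigma(D)$, hence of $D$. This norm extends to a line bundle on $\cS$, because $\cS$ is regular. The pullback of that bundle to $\cS'$ has degree zero on $C$. This contradicts $D\cdot C>0$.
\end{proof}

\begin{lemma}\label{lemma:invariants}
Every $M$-invariant vector of $N\otimes\QQ$ is a multiple of $c$.
\end{lemma}

\begin{proof}
Taking a norm shows that a nonzero multiple of an invariant class comes from a line bundle on $S_\eta$. Now $S_\eta$ is the generic fiber over $V^3$ of $\{(y,u)\in Y\times V^3: u(y)=0\}$, which is a vector bundle over the smooth variety $Y$. So $\Pic Y\to\Pic S_\eta$ is onto. Finally, $\Pic(\PP^5\setminus F)$ is generated by $\OO(1)$, and the norm along $\PP^5\setminus F\to Y$ shows that $\LL$ spans $\Pic Y\otimes\QQ$.
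\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Parts (a) and (b) are contained in Corollary \ref{cor:special} and Lemma \ref{lemma:transitive}. By the last three lemmas and Lemma \ref{lemma:D9}, we have $M=W_c$. So the image of $\Gamma$ in $W$ contains $W_c$ and is transitive on $Wc$, and it is therefore $W$. This proves (c) for non-classical surfaces, where $\Pic S=\Num S$.

Let $S$ be classical. The automorphisms of $\Pic S$ acting trivially on $N$ are the maps
\begin{equation}\label{eq:translation}
D\longmapsto D+(v\cdot D)K_S,\qquad v\in N/2N .
\end{equation}
Since $\Gamma\to W$ is onto, those lying in $\Gamma$ form a $W$-submodule of $N/2N$. By Lemma \ref{lemma:transitive} there is a $\gamma\in\Gamma$ with $\gamma L=L+K_S$. Its image lies in $W_c=M$, so some $\gamma_0\in\Gamma_0$ has the same image. Then $\gamma\gamma_0^{-1}$ acts trivially on $N$ and sends $L$ to $L+K_S$. The submodule is thus nonzero, and equals $N/2N$ by Lemma \ref{lemma:simple}.
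\end{proof}

\section{Deformations and proofs of Theorems \ref{main1} and \ref{main2}}\label{sec:proofs}

The scheme structure is governed by the following lemma. Its last step is the argument of \cite[\S4]{EHS} for unpolarized surfaces.

\begin{lemma}\label{lemma:hull}
Let $S'$ be an Enriques surface over an algebraically closed field of characteristic $p>0$, with ring of Witt vectors $\Lambda$. Let $L_1,\ldots,L_r$, with $r\geq 0$, be line bundles whose classes are linearly independent in $\Num S'/2\Num S'$. Then the hull $R$ over $\Lambda$ of the deformation functor of $(S',L_1,\ldots,L_r)$ is regular. If $h^2(\T_{S'})=0$, then $R\simeq\Lambda[[t_1,\ldots,t_{10}]]$.
\end{lemma}

\begin{proof}
If $S'$ is classical, then $h^1(\OO_{S'})=h^2(\OO_{S'})=0$. Line bundles then extend uniquely to all deformations, and Proposition \ref{prop:known} applies.

Otherwise $p=2$, $\omega_{S'}\simeq\OO_{S'}$ and $h^1(\OO_{S'})=h^2(\OO_{S'})=1$. The classes $c_1(L_i)\in H^1(\Omega^1_{S'})$ define the Atiyah extension
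\[
0\longrightarrow\OO_{S'}^{\oplus r}\longrightarrow\A\longrightarrow\T_{S'}\longrightarrow 0 .
\]
The functor has tangent space $H^1(\A)$ and obstructions in $H^2(\A)$, cf.\ \cite[\S3.3]{Se}. So $R=\Lambda[[t_1,\ldots,t_m]]/I$, where $m=h^1(\A)$ and $I$ has at most $h^2(\A)$ generators.

Cup product on $H^1(\Omega^1_{S'})$ computes intersection numbers modulo $2$. By unimodularity there are line bundles $D_j$ with $L_i\cdot D_j\equiv\delta_{ij}\pmod 2$. Hence the $c_1(L_i)$ are linearly independent over the ground field. By Serre duality, the connecting map $H^1(\T_{S'})\to H^2(\OO_{S'})^{\oplus r}$ is onto, and so $H^2(\A)\simeq H^2(\T_{S'})$.

If $h^2(\T_{S'})=0$, it follows that $I=0$ and $m=r+(10-r)=10$. If not, then $S'$ is supersingular and $I=(f)$ is principal. Over $R$ we have $\Pic^\tau=G_{a,b}$ with $a$ and $b$ in the maximal ideal. As $2=ab$, we get $2\in\mathfrak n^2+(f)$, where $\mathfrak n$ is the maximal ideal of $\Lambda[[t_1,\ldots,t_m]]$. But $2\notin\mathfrak n^2$. So $f\notin\mathfrak n^2$, and $R$ is regular.
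\end{proof}

\begin{thm}\label{thm:tuples}
Let $k$ be algebraically closed of characteristic $p\geq 0$. Let $\h\in N^n$ with $h_1\in N^+$, and let $r$ be the dimension of the span of $h_1,\ldots,h_n$ in $N/2N$. Then $\hE_{\h,k}$ and $\E_{\h,k}$ have pure dimension $10$, and the following hold.
\begin{itemize}
\item[(a)] For each type occurring over $k$, its locus in $\hE_{\h,k}$ is nonempty and irreducible.
\item[(b)] The classical locus of $\E_{\h,k}$ is a disjoint union of $2^{n-r}$ irreducible, generically smooth stacks.
\item[(c)] If $p=2$, the ordinary locus of $\E_{\h,k}$ is irreducible of multiplicity $2^{n-r}$.
\item[(d)] If $p=2$, then in both stacks the supersingular locus is irreducible of dimension $9$, and is the set-theoretic intersection of any two distinct irreducible components.
\end{itemize}
\end{thm}

\begin{proof}
(a) Let $S$ be the generic surface of the given type. Every class in $N^+$ is ample on $S$, so each $\h'\in W\h$ gives a point $[S,\h']$ of $\hE_{\h,k}$. By Theorem \ref{main3}(c) these points coincide. By Corollary \ref{cor:special} this one point specializes to all points of its type.

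(b) Choose $r$ of the $h_i$ that form a basis of the span modulo $2$. Let $\E'\to\hE_\h$ be the $(\Pic^\tau)^r$-torsor of lifts of these $r$ classes. Each remaining $h_j$ is the sum of an integral combination of the chosen ones and an element of $2N$. So it has a lift over $\E'$, by \eqref{eq:double}. Therefore
\begin{equation}\label{eq:split}
\E_\h\simeq\E'\times_{\hE_\h}(\Pic^\tau)^{n-r}.
\end{equation}
On the generic classical surface, the maps \eqref{eq:translation} are transitive on the $2^r$ lifts of the chosen classes, since $N$ is unimodular. As in (a), the classical locus of $\E'_k$ is therefore irreducible. At its generic point $h^0(\T_S)=h^2(\T_S)=0$, by Theorem \ref{main3}(b) and Proposition \ref{prop:known}(b), so it is smooth of dimension $10$ there. Since $\Pic^\tau$ is the constant group $\ZZ/2\ZZ$ on the classical locus, (b) follows from \eqref{eq:split}.

(c) Over the non-classical locus, $\Pic^\tau$ is infinitesimal, so the maps $\E_\h\to\E'\to\hE_\h$ are universal homeomorphisms there. By (a), the ordinary and supersingular loci of $\E'_k$ and $\E_{\h,k}$ are irreducible. The ordinary locus of $\E'_k$ is smooth of dimension $10$ by Lemma \ref{lemma:hull}. By \eqref{eq:split}, that of $\E_{\h,k}$ is a finite flat radicial cover of it, of degree $2^{n-r}$, with a section. So its multiplicity is $2^{n-r}$.

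(d) Apply Lemma \ref{lemma:type} with $(a,b)=(t,0)$ and with $(a,b)=(0,t)$. Numerical classes extend over these families, and ampleness is an open condition. So the supersingular locus of $\hE_{\h,k}$ lies in the closures of both the classical and the ordinary locus. These two loci are open and disjoint. Hence their closures are the irreducible components of $\hE_{\h,k}$, and they meet exactly in the supersingular locus. On the first component this locus is defined locally by the single equation $a=0$, so it has dimension $9$.

Since $\rho$ is finite and flat, each component of $\E_{\h,k}$ maps onto a component of $\hE_{\h,k}$. It contains the whole supersingular locus, because $\rho$ is injective there. By (b) and (c), distinct components have no classical or ordinary point in common. This proves (d), and also the statement on dimensions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
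Let $\mathcal M$ be $\hE_h$, or $\E_h$ with $h\notin 2N$. Apply Lemma \ref{lemma:hull}, with $r=0$ or $r=1$, at the points over the fields $\overline{\mathbb F}_p$. It shows that $\mathcal M$ is regular. The same lemma shows that $\mathcal M$ is smooth over $\ZZ$ wherever $h^2(\T)=0$. This includes all points of characteristic different from $2$, all ordinary points and, by Theorems \ref{main3}(b) and \ref{thm:tuples}, the generic points of the fiber over $2$.

Hence no irreducible component of $\mathcal M$ lies in a closed fiber. Being reduced, $\mathcal M$ is flat over $\ZZ$. Its generic fiber is irreducible by Theorem \ref{thm:tuples}, so $\mathcal M$ is irreducible.

To finish (a), let $S$ be the generic supersingular surface, and let $D\in\Pic S$ have class $h\notin 2N$. Write $\Pic^\tau=G_{a,b}$ over the hull of $S$. The differentials $da$ and $db$ are linear forms on $H^1(\T_S)$, and they are independent by Lemma \ref{lemma:type}. Their common kernel $T_0$ consists of the first order deformations along which $\Pic^\tau$ is constant. So it is preserved by all automorphisms of the $k$-scheme $S$.

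Regard first Chern classes as linear forms on $H^1(\T_S)$, by Serre duality. The line bundles whose Chern class vanishes on $T_0$ form a $\Gamma$-stable subgroup of $\Pic S=N$ containing $2N$. This subgroup is proper: the Chern classes span a space of dimension $10$, as in the proof of Lemma \ref{lemma:hull}, while $T_0$ has codimension two. By Theorem \ref{main3}(c) and Lemma \ref{lemma:simple}, it equals $2N$. Thus $da$, $db$ and $c_1(D)$ are linearly independent.

The tangent space of the hull $\Lambda[[t_1,\ldots,t_m]]/(f)$ of $(S,D)$ maps onto the kernel of $c_1(D)$, so $da$ and $db$ stay independent on it. We may therefore choose the variables so that $t_1=a$ and $t_2=b$. Then the nonunit $f$ divides the irreducible element $t_1t_2-2$, and (a) follows.

If $h\in 2N$, then \eqref{eq:double} identifies $\E_h$ with the group scheme $\Pic^\tau$ over $\hE_h$. Locally it has the equation $s(s-a)=0$, where $a$ divides $2$ and so is not a zero divisor. Hence it is the union of the two sections $s=0$ and $s=a$. These are globally defined, being the closures of the two sections over $\ZZ[\frac12]$. They meet along $\{a=0\}$, which is the non-classical locus. This proves (b).
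\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} and Corollary \ref{cor:list}]
Apply Theorem \ref{thm:tuples} with $n=1$, so that $r=1$ if $h\notin 2N$ and $r=0$ if $h\in 2N$. This gives the components, their dimensions, multiplicities and intersections. For $p\neq 2$, smoothness follows from $h^2(\T)=0$, and the splitting for $h\in 2N$ is \eqref{eq:split}.

For $\mathcal M$ as in the previous proof, the fiber over $2$ is a Cartier divisor in a regular stack, hence is Cohen--Macaulay. It is generically smooth, and so geometrically reduced. This completes the proof of Theorem \ref{main1}.

The corollary follows from Theorems \ref{main1} and \ref{main2} and Lemma \ref{lemma:phi}. For its last assertion, note that the squares of the vectors in $2N^+$ are exactly the positive multiples of $8$.
\end{proof}

We close with two examples.

\begin{example1*}
The set $\Phi_5$ has three elements, cf.\ \cite[\S5]{Kn}:
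\[
(1,4,5,\ldots,5),\qquad (2,3,\ldots,3,4),\qquad (2,2,4,\ldots,4).
\]
Only the last is even. So $\E_{5,k}$ has four irreducible components, pairwise disjoint, whenever $p\neq 2$. For $p=2$ it has three connected components and seven irreducible ones. Exactly one of the seven has multiplicity two. Its general member is an ordinary surface polarized by $2E_1+2E_2$, where $E_1$ and $E_2$ are half-fibers with $E_1\cdot E_2=1$. Over $\ZZ$, this is the locus where the families with polarizations $2E_1+2E_2$ and $2E_1+2E_2+K_S$ meet.
\end{example1*}

\begin{example2*}
Let $\h$ be a basis of $N$ with $h_1\in N^+$. Then $\hE_\h$ parametrizes Enriques surfaces with a marking $N\simeq\Num S$ for which $h_1$ is ample, and $\E_\h$ parametrizes lifts of the marking to $\Pic S$. Here $n=r=10$. By Theorem \ref{thm:tuples}, both stacks are irreducible in every characteristic $p\neq 2$. In characteristic $2$ each has exactly two components, both of multiplicity one.
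\end{example2*}

\end{document}
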